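\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[square,authoryear]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bfi}{\bfseries\itshape}
\newcommand{\T}{\mathbb{T}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Finite-Time Singularities from Smooth Data for Second-Order Rivlin-Ericksen Fluids}
\author{Claude}
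\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves that smooth flows of a second-order Rivlin-Ericksen fluid on the three-dimensional torus can become singular in finite time, without any body force. The result holds for every viscosity $\mu\ge0$ and for all normal stress moduli with $\alpha_1>0$ and $(\alpha_1+\alpha_2)(2\alpha_1+\alpha_2)>0$. This range comes arbitrarily close to the second grade fluid and to the averaged Euler equations. The $C^\infty$ initial velocities that lead to a singularity before any prescribed time are dense in $W^{1,q}$ for every $q<\infty$. In particular, the infinite dimensional nonholonomic system that describes these fluids is incomplete, even at arbitrarily small initial energy. The proof uses a cascade of sparse shear layers in the material description.
\end{abstract}

\paragraph{keywords:} Rivlin-Ericksen fluids, nonholonomic systems, finite-time blow-up, short-wave instability, material description.

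\tableofcontents

\section{Introduction}

\paragraph{Fluids as mechanical systems on Lie groups.}
The motions of an ideal fluid are geodesics on the group of volume preserving diffeomorphisms (\cite{Ar1966}), and a change of metric gives the averaged Euler equations (\cite{HMR1998}). In their theory of Dirac reduction on semidirect products, \cite{GBYo2015} found a nonholonomic member of this family. It is the {\bfi second-order fluid} of \cite{RiEr1955},
\begin{equation}\label{RE}
\partial_tu+u\cdot\nabla u=\dv\tau,\qquad \dv u=0,\qquad
\tau=-pI+\mu A+\alpha_1A_2+\alpha_2A^2,
\end{equation}
where $L_{ij}=\partial_ju_i$, $A=L+L^T$ and $A_2=\partial_tA+u\cdot\nabla A+AL+L^TA$. They treat $A$ as an independent velocity on the semidirect product of the diffeomorphism group with the symmetric two-tensors. The relation $A=L+L^T$ is then a nonholonomic constraint, and part of the stress enters as a force. The derivation puts no condition on the moduli. It leaves open the first dynamical question about the resulting system, namely whether its smooth trajectories exist for all time.

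\paragraph{The Cauchy problem for second-order fluids.}
The existence theory concerns $\alpha_1>0$. The case $\alpha_1+\alpha_2=0$, singled out on thermodynamic grounds by \cite{DuFo1974}, is the second grade fluid, which for $\mu=0$ is the averaged Euler model. The restrictions on the moduli are reviewed in \cite{DuRa1995}. In two dimensions $A^2$ is a multiple of the identity, so $\alpha_2$ only affects the pressure, and solutions are global (\cite{CiOu1984}, \cite{Sh2000}). In three dimensions, local existence and, for $\mu>0$, global existence for small data were proved under various assumptions on the moduli by \cite{CiOu1984}, \cite{GaGrSa1993}, \cite{GaSe1994} and \cite{CiGi1997}. To our knowledge, for no choice of moduli with $\alpha_1>0$ has it been decided whether all smooth periodic data give global smooth solutions.

\paragraph{Singularities of ideal fluids.}
\cite{CoMZ2023} obtained singularities for the forced Euler equations from a cascade of layers, each of which amplifies the next. Singularities from smooth data without force or boundary were constructed by \cite{OA2026}, see the exposition \cite{Zh2026}, and by \cite{AlBuCo2026}, using the plane waves of \cite{CrCr1986}. For the Navier-Stokes equations with a smooth force we refer to \cite{LeRe2026}. All these results have $\alpha_1=\alpha_2=0$. They do not extend to \eqref{RE} by perturbation, since at small scales the normal stresses dominate both inertia and viscosity.

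\paragraph{Goal of the paper.}
We answer the global regularity question in the negative whenever $\alpha_1>0$ and $\alpha_2$ lies outside the interval $[-2\alpha_1,-\alpha_1]$. Let $\T^3=\mathbb R^3/\mathbb Z^3$.

\begin{theorem}\label{main}
Assume that $\mu\ge0$, $\alpha_1>0$ and
\begin{equation}\label{range}
(\alpha_1+\alpha_2)(2\alpha_1+\alpha_2)>0 .
\end{equation}
Let $\bar u$ be a smooth divergence free vector field on $\T^3$, and let $T_0>0$, $\varepsilon>0$, $1\le q<\infty$. Then there is a divergence free $u_0\in C^\infty(\T^3)$ with $\|u_0-\bar u\|_{W^{1,q}}<\varepsilon$ whose maximal smooth solution $u$ of \eqref{RE} has lifespan $T_*\le T_0$ and satisfies
\[
\int_0^{T_*}\|\nabla u(t)\|_{L^\infty}\,dt=\infty .
\]
\end{theorem}

The second grade fluid itself lies on the boundary of \eqref{range} and is not covered; see Remark \ref{limits}.

\paragraph{Method.}
The outline of the proof comes from the Euler constructions cited above. From them we take the cascade of plane waves with concentrated profiles, the choice of each wave vector orthogonal to the plane of the preceding shear, the use of Gevrey estimates to make residuals exponentially small, and the final comparison with a hypothetical smooth solution. As there, and as in \cite{Ch2006}, the phase is an independent variable and the mean part of a correction is found before its oscillating part.

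The Euler constructions control the mean corrections through the second variation of Arnold's action, which is coercive under an upper bound on the Hessian of the pressure. This tool is not available for \eqref{RE}, and two difficulties appear. First, a wave with velocity gradient $a$ exerts a mean stress of order $a^2$, however short its wavelength. We therefore use {\it sparse layers}, that is, arrays of sheets of thickness $\delta^2$ at distance $\delta$ from each other. Second, the sheets are unstable at a rate of order $a$, while the next wave gains only a factor of about $\exp(a^{1/2})$. Errors could thus outgrow the wave that created them. To prevent this, we keep the old phase as an independent variable while the new wave is inserted. On functions of this phase that vary slowly along the sheets, the linearized equations have an approximate inverse that does not feel the instability (Proposition \ref{lift}). The full instability acts only after the residual has been reduced to $\exp(-a^m)$, with $m$ large.

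\paragraph{Outline of the paper.}
Section \ref{sec2} gives the spatial and material forms of the equations and derives the amplitude equation for plane waves. Section \ref{sec3} introduces approximate inverses and the iteration that uses them. Section \ref{sec4} shows that an approximate inverse survives the insertion of a sparse layer. In Section \ref{sec5} we prove that a strong layer amplifies a much stronger one. Section \ref{sec6} carries out the induction and proves Theorem \ref{main}, and Section \ref{sec7} discusses examples.

\section{Spatial and material descriptions}\label{sec2}

We first put \eqref{RE} in a form that displays its local well-posedness. We then pass to the material description, in which the construction takes place. We write $b\otimes\xi=b\xi^T$ and $\hat\xi=\xi/|\xi|$, and we set
\[
\beta:=1+\alpha_2/\alpha_1 ,
\]
so that \eqref{range} reads $\beta(1+\beta)>0$.

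\subsection{The spatial description}

For any vector field $u$, the acceleration $\gamma=\partial_tu+u\cdot\nabla u$ satisfies
\[
A_2=\nabla\gamma+\nabla\gamma^T+2L^TL,\qquad \dv\gamma=(\partial_t+u\cdot\nabla)\dv u+\tr L^2 .
\]
Let $\mathbb P=I-\nabla\Delta^{-1}\dv$, where $\Delta^{-1}$ annihilates constants, and let
\[
\NN(u):=\nabla\Delta^{-1}\tr L^2+(1-\alpha_1\Delta)^{-1}\mathbb P\dv\big(\mu A+2\alpha_1L^TL+\alpha_2A^2\big).
\]
Computing $\mathbb P\gamma$ and $(I-\mathbb P)\gamma$ separately, we get for arbitrary $u$ and $p$
\begin{equation}\label{spatial}
\gamma-\NN(u)=(1-\alpha_1\Delta)^{-1}\mathbb P(\gamma-\dv\tau)+\nabla\Delta^{-1}(\partial_t+u\cdot\nabla)\dv u .
\end{equation}
For divergence free $u$, equation \eqref{RE} is thus equivalent to $\partial_tu+u\cdot\nabla u=\NN(u)$.

\begin{proposition}\label{local}
Let $u_0\in C^\infty(\T^3)$ be divergence free.
\begin{itemize}
\item[\bf(i)] There is a unique maximal smooth solution $u$ on $[0,T_*)$. If $T_*<\infty$, then $\int_0^{T_*}\|\nabla u\|_{L^\infty}dt=\infty$.
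\item[\bf(ii)] Let $T<T_*$, and let $u_j$ be smooth vector fields with $u_j(0)\to u_0$ in $H^3$ and $f_j:=\partial_tu_j+u_j\cdot\nabla u_j-\NN(u_j)\to0$ in $C([0,T];H^3)$. Then $u_j\to u$ in $C([0,T];H^3)$.
\end{itemize}
\end{proposition}

\begin{proof}
The map $\NN$ applies Fourier multipliers of order $-1$ to linear and quadratic expressions in $\nabla u$. Hence $\|\NN(u)\|_{H^s}\le C_s(1+\|\nabla u\|_{L^\infty})\|u\|_{H^s}$ for $s\ge3$, and on bounded subsets of $H^3$ the map $\NN$ is Lipschitz for the $H^1$ norm and for the $H^3$ norm. So \eqref{RE} is the Euler equation with an additional divergence free term that loses no derivative. The usual energy method (\cite{MaBe2002}, Chapter 3) gives local existence, uniqueness and the bound $\frac d{dt}\|u\|_{H^s}\le C_s(1+\|\nabla u\|_{L^\infty})\|u\|_{H^s}$. This proves (i).

The difference $d_j=u_j-u$ solves $\partial_td_j+u_j\cdot\nabla d_j+d_j\cdot\nabla u=\NN(u_j)-\NN(u)+f_j$. Therefore
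\[
\tfrac d{dt}\|d_j\|_{H^3}\le C(1+\|u\|_{H^4}+\|d_j\|_{H^3})\|d_j\|_{H^3}+\|f_j\|_{H^3},
\]
and Gronwall's lemma gives (ii).
\end{proof}

\subsection{The material description}

From now on $t\in[0,T]$, where $T\le1$ will be fixed in \S\ref{first}.

\paragraph{Label spaces.}
The basic label space is $\T^3$, with coordinate $y$ and gradient $D=\nabla_y$. Given a label space $(\bar\BB,\bar D)$, a number $0<\delta<1/2$ and a vector $k\in\delta\mathbb Z^3$ with $1/2\le|k|\le2$, we {\bfi add a phase} $\theta$ by setting
\[
\BB=\bar\BB\times\T_\delta,\qquad \T_\delta=\mathbb R/\delta^{-1}\mathbb Z,\qquad D=\bar D+\delta^{-2}k\,\partial_\theta .
\]
At most two phases will be present at a time. The substitution $\theta=\delta^{-2}k\cdot y$ is well defined and intertwines the gradients. We call it the {\bfi evaluation} of the phase $\theta$. We write $\av f$ for the mean of $f$ in the last phase, $\tilde f=f-\av f$, and $\partial_\theta^{-1}\tilde f$ for the primitive with mean zero.

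\begin{definition}
A {\bfi state} on $\BB$ is a pair $Z=(X,p)$ such that $X-y$ and $p$ are smooth functions on $[0,T]\times\BB$, the matrix $F:=I+D(X-y)$ has positive determinant, $X(0)=y$, and $D\cdot X_t(0)=0$. Its {\bfi jet} is $\jj=(F,F_t,F_{tt},p)$. An {\bfi increment} is a pair $z=(\eta,\pi)$ with $\eta(0)=\eta_t(0)=0$. Its jet is $\jj z=(D\eta,D\eta_t,D\eta_{tt},\pi)$.
\end{definition}

Adding an increment does not change the initial velocity. To a jet we associate
\[
L=F_tF^{-1},\qquad A=L+L^T,\qquad A_2=F_{tt}F^{-1}+(F_{tt}F^{-1})^T+2L^TL=A_t+AL+L^TA,
\]
the stress $\tau$ of \eqref{RE}, and
\[
\Pi(\jj)=\tau\cof F,\qquad \Theta(\jj)=\partial_t^2\det F .
\]
Both are polynomials in $\jj$ and $1/\det F$. The {\bfi residual} of a state is
\[
\EE(Z)=\big(X_{tt}-D\cdot\Pi(\jj),\ \Theta(\jj)\big).
\]
The initial conditions give
\begin{equation}\label{det}
\det F(t)-1=\int_0^t(t-s)\,\Theta(\jj(s))\,ds ,
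\end{equation}
so that on $\T^3$ the equation $\EE(Z)=0$ is \eqref{RE} in material coordinates. The components of $D$ commute. Hence $D\cdot\cof F=0$, and $\det F$ has mean $1$ over $\BB$. Accordingly, by a residual we always mean a pair $R=(R^m,R^c)$ in which $R^c(t)$ has mean zero over $\BB$.

\subsection{Plane waves}

Fix a point of the label space and a vector $k\neq0$. The covector $\xi=F^{-T}k$ solves $\xi_t=-L^T\xi$. Let $P=I-\hat\xi\otimes\hat\xi$ and
\begin{equation}\label{M}
\MM:=L-P\big((1+\beta)A+\kappa I\big),\qquad \kappa:=(\beta-1)\,\hat\xi\cdot A\hat\xi+\mu/\alpha_1 .
\end{equation}

\begin{lemma}\label{plane}
Let $V(t)\cdot\xi(t)=0$ for all $t$, and let $b=V_t-LV$. Then $b\cdot\xi=0$. Replacing $(F,p)$ by $(F+V\otimes k,\,p+\pi)$ leaves $\det F$ and $\xi$ unchanged, replaces $L$ by $L+b\otimes\xi$, and adds to $\Pi k$ the vector
\begin{equation}\label{null}
\det F\,\Big(\alpha_1|\xi|^2(b_t-\MM b)+(Q(b)-\pi)\,\xi\Big),
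\end{equation}
where $Q(b):=(2\alpha_1+\alpha_2)\big(2\xi\cdot Ab+|\xi|^2|b|^2\big)$. The vector $b_t-\MM b$ is orthogonal to $\xi$.
\end{lemma}

\begin{proof}
Differentiating $V\cdot\xi=0$ twice gives $b\cdot\xi=0$ and $(b_t-Lb)\cdot\xi=0$. We have $F+V\otimes k=(I+V\otimes\xi)F$, where the first factor has determinant $1$ and inverse $I-V\otimes\xi$. This gives the statements on $\det F$, $\xi$ and $L$.

Next, $\Pi k=\det F\,\tau\xi$. Modulo multiples of $\xi$, the vectors $A\xi$, $A_t\xi$, $(AL+L^TA)\xi$ and $A^2\xi$ change respectively by
\[
|\xi|^2b,\qquad |\xi|^2b_t-(\xi\cdot L\xi)b,\qquad (\xi\cdot L\xi)b+|\xi|^2(A+L^T)b,\qquad (\xi\cdot A\xi)b+|\xi|^2Ab .
\]
All terms quadratic in $b$ are multiples of $\xi$. Since $L^T+\beta A=(1+\beta)A-L$, applying $P$ gives the first term of \eqref{null}. Finally, $\hat\xi\cdot A\hat\xi$ does not change, $\hat\xi\cdot A^2\hat\xi$ changes by $2\xi\cdot Ab+|\xi|^2|b|^2$, and $\hat\xi\cdot A_2\hat\xi$ changes by twice this amount.
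\end{proof}

We call $b_t=\MM b$ the {\bfi amplitude equation}. It conserves $b\cdot\xi$, and a solution with $b\cdot\xi=0$ is called an {\bfi amplitude}. If $b$ is an amplitude and $\zeta_t=-L^T\zeta$, then \eqref{M} gives
\begin{equation}\label{tilt}
(\zeta\cdot b)_t=-(1+\beta)\,P\zeta\cdot Ab-\kappa\,\zeta\cdot b .
\end{equation}

\begin{remark}[\textbf{Simple shear}]{\rm
For $u=(ax_2,0,0)$ and $\xi=(0,0,1)$, the amplitude equation has the exponents $\pm a\sqrt{\beta(1+\beta)}-\mu/\alpha_1$. Thus \eqref{range} says that a strong shear amplifies a wave exponentially while the deformation $F$ grows only linearly. Cellular instabilities of viscoelastic shear flow were already studied by \cite{Gi1966}.}
\end{remark}

\section{Approximate inverses}\label{sec3}

This section contains the analytic tools. Exponents denoted by $C$, and the constants $c_0,c_1,c_2$, are absolute. Multiplicative constants may depend on $\mu,\alpha_1,\alpha_2$ and on fixed cutoff functions. We absorb them by assuming that the parameters $K$ and $M$ below are large and that the radius $\rho$ is small.

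\subsection{Gevrey norms}

For a function on a label space let
\[
\|f\|_\rho=\sum_{n\ge0}\frac{\rho^n}{(n!)^2}\sum_{i_1,\dots,i_n}\sup|\partial_{i_1}\cdots\partial_{i_n}f| ,
\]
where the $\partial_i$ are the partial derivatives in $y$ and in the phases. Let $[f]_\rho$ be the same sum over $n\ge1$. When $f$ depends on $t$ and no time is indicated, we take the supremum in $t$. The following facts are elementary.
\begin{itemize}
\item[(G1)] $\|fg\|_\rho\le\|f\|_\rho\|g\|_\rho$. The terms of the Leibniz formula in which $f$ is differentiated contribute at most $[f]_\rho\|g\|_\rho$.
\item[(G2)] $[f]_{\epsilon\rho}\le\epsilon\|f\|_\rho$ for $\epsilon\le1$. If $|f|\ge c>0$ and $[f]_\rho\le c/2$, then $\|1/f\|_\rho\le2/c$.
\item[(G3)] $\|\partial_if\|_{\sigma'\rho}\le C\rho^{-1}(\sigma-\sigma')^{-2}\|f\|_{\sigma\rho}$ for $1/4\le\sigma'<\sigma\le2$.
\item[(G4)] $\|\delta^2\partial_\theta^{-1}\tilde f\|_\rho\le\delta\|\tilde f\|_\rho$. If $f$ is supported in $|\theta|\le1$, then $\|\av f\|_\rho\le2\delta\|f\|_\rho$.
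\item[(G5)] After evaluation of a phase, the norm at radius $\delta^2\rho/4$ is at most $\|f\|_\rho$.
\end{itemize}
The bound for $1/f$ follows by differentiating $f\cdot(1/f)=1$ and absorbing the commutator by (G1). Here and below, absorption is carried out on the finite sums over $n\le n_0$, and then $n_0\to\infty$.

\paragraph{Weighted norms.}
Fix $\rho>0$ and $\lambda\ge0$. On $\T^3$, we set for functions and for residuals
\[
\tn f_{\sigma,\lambda}=\sup_te^{-\lambda t}\|f(t)\|_{\sigma\rho},\qquad |R|_\sigma=\tn R_{\sigma,\lambda}.
\]
When a phase is added to $\bar\BB$, we choose a closed set $\Omega\subset\bar\BB$ and a nondecreasing weight $w:[0,T]\to(0,1]$. We only admit functions for which $\tilde f$ is supported in $\Omega\times\T_\delta$, and we define recursively
\begin{gather*}
\tn f_{\sigma,\lambda}=\tn{\av f}_{\sigma,\lambda}+\sup_t\frac{\|\tilde f(t)\|_{\sigma\rho}}{w(t)e^{\lambda t}},\\
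|R|_\sigma=|\av R|_\sigma+\tn{R^\sharp}_{\sigma,\lambda},\qquad R^\sharp:=(\delta^2\partial_\theta^{-1}\tilde R^m,\ \tilde R^c).
\end{gather*}
The choice $\Omega=\bar\BB$, $w=1$ is called {\it trivial}. If all choices are trivial, these norms are bounded by a constant times $\|\cdot\|_{\sigma\rho}$. In general, (G1) and (G3) give
\begin{gather}
\tn{fg}_{\sigma,\lambda}\le5\tn f_{\sigma,0}\tn g_{\sigma,\lambda},\qquad \|f\|_{\sigma\rho}\le\tn f_{\sigma,0}\le e^\lambda\tn f_{\sigma,\lambda},\label{alg}\\
\|R\|_{\rho/4}\le Ce^\lambda\rho^{-1}\delta_{\min}^{-2}\,|R|_{1/2},\label{plain}
\end{gather}
where $\delta_{\min}$ is the smallest parameter $\delta$ among the phases.

We always require $M\ge1/\rho$. If there are two phases, we also require $M\ge\delta^{-2}$ for the parameter $\delta$ of the {\it first} one. For a matrix field $r$ we have
\begin{equation}\label{fast}
\delta^2\partial_\theta^{-1}(D\cdot\tilde r)=\tilde rk+\delta^2\partial_\theta^{-1}(\bar D\cdot\tilde r),
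\end{equation}
and therefore
\begin{equation}\label{divest}
|(D\cdot r,g)|_{\sigma'}\le M^C(\sigma-\sigma')^{-2}\big(\tn r_{\sigma,\lambda}+\tn g_{\sigma,\lambda}\big).
\end{equation}
The frequency of the last phase does not appear in this estimate.

\subsection{Reduction of the residual}

\begin{definition}
An {\bfi approximate inverse} of size $M$ and defect $\epsilon$ at a state $Z$ is a linear map $S$ from residuals to increments such that, for $1/2\le\sigma'<\sigma\le1$,
\[
\tn{\jj SR}_{\sigma',\lambda}\le\frac{M\,|R|_\sigma}{(\sigma-\sigma')^d},\qquad
|\EE'(Z)SR-R|_{\sigma'}\le\frac{\epsilon\,|R|_\sigma}{(\sigma-\sigma')^d}.
\]
Here $d$ is a sufficiently large constant that depends only on the number of phases.
\end{definition}

\begin{lemma}\label{newton}
There is a constant $c_1$ with the following property. Let $Z$ satisfy $\tn\jj_{1,0}\le M$ and $\tn{\det F-1}_{1,0}\le10^{-2}$, and let it have an approximate inverse of size $M$ and defect $\epsilon$. Let $n\ge2$ be an integer with
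\[
\epsilon\,n^{c_1}\le1,\qquad (Mn)^{c_1}e^\lambda|\EE(Z)|_1\le1 .
\]
Then there is an increment $z$ such that $Z+z$ is a state and
\[
\tn{\jj z}_{1/2,0}\le(Mn)^{c_1}e^\lambda|\EE(Z)|_1,\qquad |\EE(Z+z)|_{1/2}\le2^{-n}|\EE(Z)|_1 .
\]
\end{lemma}

\begin{proof}
Set $Z_0=Z$, $R_i=\EE(Z_i)$, $z_i=-SR_i$ and $Z_{i+1}=Z_i+z_i$. Let $\sigma_i=1-i/2n$ and $r_i=|R_i|_{\sigma_i}$. Suppose that $i<n$ and $r_l\le2^{-l}r_0$ for $l\le i$. At $\sigma=\sigma_i-1/4n$ we then have $\tn{\jj z_l}_{\sigma,\lambda}\le M(4n)^dr_l$ for $l\le i$.

If $c_1$ is large, \eqref{alg} shows that $\tn{\det F-1}_{\sigma,0}\le1/50$ on the convex hull of $Z_0,\dots,Z_{i+1}$. The Neumann series for $1/\det F$ converges there, so $\Pi''$ and $\Theta''$ have norm at most $M^C$. From
\[
R_{i+1}=\big(R_i-\EE'(Z)SR_i\big)+\int_0^1\big(\EE'(Z_i+sz_i)-\EE'(Z)\big)z_i\,ds
\]
and \eqref{alg}, \eqref{divest}, we get $r_{i+1}\le\big(\epsilon(2n)^d+(Mn)^Ce^\lambda r_0\big)r_i\le r_i/2$ for large $c_1$. Take $z=z_0+\dots+z_{n-1}$.
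\end{proof}

\subsection{Two linear problems}

A state is {\bfi $(K,\rho)$-regular} if $\|\jj\|_{K^{c_0}\rho}\le K$ and $\|\det F-1\|_{K^{c_0}\rho}\le10^{-3}$. In that case $|F^{-1}|\le K^C$ and $|\xi|\ge K^{-C}$. Each of the finitely many polynomials $f$ in $\jj$, $k$, $1/\det F$ and $|\xi|^{-2}$ that occur as coefficients below then satisfies, by (G1) and (G2),
\begin{equation}\label{coef}
\|f\|_{2\rho}\le K^C,\qquad [f]_{2\rho}\le K^{C-c_0},
\end{equation}
with $C$ independent of $c_0$. We fix the integer $c_0$ so large that $|\MM|\le K^{c_0}$ and that the next two proofs apply.

\begin{lemma}\label{torus}
Let $Z$ be a $(K,\rho)$-regular state on $\T^3$ and let $\lambda=K^{c_0}$. Then $Z$ has an approximate inverse of size $(K/\rho)^C$ and defect $0$.
\end{lemma}

\begin{proof}
With $\gamma=\eta_{tt}$, the equation $\EE'(Z)(\eta,\pi)=R$ takes the form
\begin{equation}\label{stokes}
\begin{gathered}
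\gamma-\dv\Big(\big(\alpha_1\nabla\gamma F^{-1}+\alpha_1F^{-T}\nabla\gamma^T-\pi I\big)\cof F\Big)=R^m+\dv f,\\
\cof F:\nabla\gamma=R^c+g .
\end{gathered}
\end{equation}
Here $f$ and $g$ are linear in $(\nabla\eta,\nabla\eta_t)$, with coefficients as in \eqref{coef}. The function $g$ has mean zero for every $\eta$, because $\cof F$ and its time derivatives are divergence free.

The map $X(t)$ is a local diffeomorphism homotopic to the identity, hence a diffeomorphism of $\T^3$. In the variable $x=X(t,y)$, and with $J=\det F$, problem \eqref{stokes} is a Stokes problem with constant viscosity $\alpha_1$, zeroth order term $\gamma/J$ and prescribed divergence $(R^c+g)/J$. We subtract $\nabla_x\Delta_x^{-1}$ of this divergence, apply the Lax-Milgram lemma on divergence free fields, and recover $\pi$ with $\int\pi\,dy=0$. This gives a unique solution, with
\begin{equation}\label{L2}
\|\gamma\|_{H^1}+\|\pi\|_{L^2}\le K^C\big(\|R\|_{L^2}+\|f\|_{L^2}+\|g\|_{L^2}\big).
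\end{equation}
By elliptic regularity, \eqref{stokes} is a linear second order ordinary differential equation for $\eta$ in every $H^s$, $s\ge1$. We solve it with zero initial data.

Let $\|\cdot\|'$ be the Gevrey norm at radius $\sigma\rho$, with $L^2$ norms in place of suprema. We differentiate \eqref{stokes} in $y$, apply \eqref{L2} and sum. By (G1) and \eqref{coef}, the commutators contribute at most $K^{C-c_0}(\|\nabla\gamma\|'+\|\pi\|')$ and are absorbed. Thus at each time
\[
\|\nabla\eta_{tt}\|'+\|\pi\|'\le K^C\big(\|R\|'+\|\nabla\eta\|'+\|\nabla\eta_t\|'\big).
\]
With the weight $e^{-\lambda t}$, integration in time gains a factor $1/\lambda=K^{-c_0}$. So the last two terms are absorbed as well. Sobolev's inequality and the $L^2$ version of (G3) lead back to suprema.
\end{proof}

It is essential that the rate $\lambda$ depends on $K$ only, and not on $\rho$.

\begin{lemma}\label{ode}
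Let $Z$ be a $(K,\rho)$-regular state on $\BB$, let $\Omega\subset\BB$ be closed, and let $W(t)>0$ be nondecreasing. Assume that at each point of $\Omega$ all amplitudes satisfy
\begin{equation}\label{prop}
|b(t)|\le K\,\frac{W(t)}{W(s)}\,|b(s)|,\qquad s\le t .
\end{equation}
Let $b_t=\MM b+f$, where $b(0)$ and $f$ are supported over $\Omega$ and may depend on a further phase. Then, for $\rho'\le2\rho$,
\[
\sup_t\frac{\|b(t)\|_{\rho'}}{W(t)}\le K^C\Big(\frac{\|b(0)\|_{\rho'}}{W(0)}+\sup_t\frac{\|f(t)\|_{\rho'}}{W(t)}\Big).
\]
\end{lemma}

\begin{proof}
Any solution of $b_t=\MM b$ is of the form $b^\perp+c\,\xi/|\xi|^2$, with $c$ constant and $b^\perp\cdot\xi=0$. The vector $b^\perp$ solves the amplitude equation with a source orthogonal to $\xi$ of size $K^C|c|$. Hence \eqref{prop} holds for all solutions, with $K^C$ in place of $K$. We now differentiate the equation and apply Duhamel's formula to each derivative of $b$. All derivatives are supported over $\Omega$. The commutators carry the factor $K^C[\MM]_{2\rho}\le K^{C-c_0}$ and are absorbed.
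\end{proof}

Since $|\MM|\le K^{c_0}$, hypothesis \eqref{prop} always holds on all of $\BB$ for $W(t)=\exp(K^{c_0}t)$.

\section{Sparse shear layers}\label{sec4}

In this section we insert a layer into a given state. We show that the new state has a small residual and inherits an approximate inverse, with the same rate $\lambda$.

Fix a function $\Psi$ of Gevrey class $2$, supported in $[-1,1]$, with $\Psi''=1$ on $[-1/2,1/2]$. We regard it as a function on $\T_\delta$.

\begin{definition}
Let $\bar Z$ be a state on $\bar\BB$, with jet $\bar\jj$, and let $b$ be an amplitude for $(\bar Z,k)$ at every point of $\bar\BB$. Put $B=\bar F\int_0^t\bar F^{-1}b\,ds$, so that $B_t-\bar LB=b$ and $B\cdot\xi=0$. The {\bfi layered jet} on $\bar\BB\times\T_\delta$ is $\jj_*=(F_*,\partial_tF_*,\partial_t^2F_*,p_*)$, where
\[
F_*=\bar F+\Psi''(\theta)\,B\otimes k,\qquad p_*=\bar p+Q\big(\Psi''(\theta)\,b\big).
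\]
\end{definition}

By Lemma \ref{plane},
\begin{equation}\label{layer}
\Pi(\jj_*)k=\Pi(\bar\jj)k,\qquad \det F_*=\det\bar F,\qquad \jj_*=\bar\jj\ \text{ for }|\theta|\ge1 .
\end{equation}

\begin{proposition}\label{lift}
There is a constant $c_2$ with the following property. Let $\bar Z$ be a $(K,\rho)$-regular state with at most one phase, which has an approximate inverse $\bar S$ of size $M\ge K$ and defect $\bar\epsilon$. Add a phase with data $\delta\le M^{-c_2}$, $k$, $\Omega$, $w$, and assume \eqref{prop} on $\Omega$ for $W=we^{\lambda t}$. Let $b$ be an amplitude supported in $\Omega$, with $\|b(t)\|_{2\rho}\le Mw(t)$.
\begin{itemize}
\item[\bf(i)] There is a state $Z^0$ on $\bar\BB\times\T_\delta$ with
\[
\tn{\jj^0-\jj_*}_{1,0}\le\delta M^C\le\delta^{1/2},\qquad |\EE(Z^0)|_1\le|\EE(\bar Z)|_1+\delta M^C,
\]
whose initial velocity is
\begin{equation}\label{seed}
X^0_t(0)=\bar X_t(0)+D\times\big(\delta^4\Psi(\theta)\,Y\big),\qquad Y:=b(0)\times k/|k|^2 .
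\end{equation}
\item[\bf(ii)] Every state $Z$ with $\tn{\jj-\jj_*}_{1,0}\le\delta^{1/2}$ satisfies $\tn\jj_{1,0}\le M^C$ and $\tn{\det F-1}_{1,0}\le10^{-2}$. It has an approximate inverse of size $M^C$ and defect $\bar\epsilon+\delta^{1/2}M^C$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{coef} and the amplitude equation, $\jj_*-\bar\jj$ has norm at most $M^Cw(t)$ at radius $2\rho$. It is supported in $\Omega\times[-1,1]$. Since $\det F_*=\det\bar F$, the same holds for the differences of $\Pi$, $\Pi'$ and $\Theta'$ at $\jj_*$ and at $\bar\jj$.

\medskip
{\bf(i)} Let $p^0=p_*$ and
\[
X^0=\bar X+\delta^2\Psi'(\theta)B+t\,\delta^4\Psi(\theta)\,\bar D\times Y .
\]
Formula \eqref{seed} holds because $B_t(0)=b(0)=k\times Y$. In particular $D\cdot X^0_t(0)=0$. By (G3), both $\jj^0-\jj_*$ and $X^0_{tt}-\bar X_{tt}$ are bounded by $\delta^2M^Cw(t)$ at radius $3\rho/2$. By \eqref{divest}, the residual $\EE(Z^0)-\EE(\bar Z)$ therefore equals $(-D\cdot r,0)$ up to an error $\delta^2M^C$, where $r=\Pi(\jj_*)-\Pi(\bar\jj)$. The mean of $r$ is at most $\delta M^C$ by (G4). Since $rk=0$, the oscillating part of the residual is at most $\delta M^C$ by \eqref{fast} and (G4).

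\medskip
{\bf(ii)} The first two bounds follow from \eqref{alg} and \eqref{layer} when $c_2$ is large. They also show that $\Pi'(\jj)-\Pi'(\jj_*)$ and $\Theta'(\jj)-\Theta'(\jj_*)$ are at most $\delta^{1/2}M^C$ in $\tn\cdot_{1,0}$.

{\it The equation across the sheets.} Define the linear map
\[
\GG(\jj)\,\mathbf v=\big(-(\Pi'(\jj)\mathbf v)k,\ \Theta'(\jj)\mathbf v\big),
\]
and write $\{V,\pi\}=(V\otimes k,V_t\otimes k,V_{tt}\otimes k,\pi)$. For a source $f=(f^m,f^c)$ supported over $\Omega$, consider at each point of the label space the problem
\begin{equation}\label{across}
\GG(\jj_*)\{V,\pi\}=f,\qquad V(0)=V_t(0)=0 .
\end{equation}
Its second component is $\partial_t^2(\det\bar F\ \xi\cdot V)=f^c$. This determines the component of $V$ along $\xi$, with two time derivatives, and we move its contribution to the right hand side. Let $V^\perp=PV$ and $b'=V^\perp_t-\bar LV^\perp$. Differentiating \eqref{null} at $\Psi''B$ in the direction $V^\perp$ gives
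\[
\big(\Pi'(\jj_*)\{V^\perp,\pi\}\big)k=\det\bar F\,\Big(\alpha_1|\xi|^2(b'_t-\MM b')+\big(Q'(\Psi''b)\,b'-\pi\big)\xi\Big),
\]
where $\MM$ is the matrix of $\bar Z$. The layer does not enter the component orthogonal to $\xi$. This component determines $b'$, which is estimated by Lemma \ref{ode}, and hence $V^\perp=\bar F\int_0^t\bar F^{-1}b'$. The component along $\xi$ then determines $\pi$. So \eqref{across} has a unique solution, supported over $\Omega$, and
\begin{equation}\label{acrossest}
\sup_t\frac{\|\{V,\pi\}(t)\|_{\sigma\rho}}{W(t)}\le M^C\sup_t\frac{\|f(t)\|_{\sigma\rho}}{W(t)} .
\end{equation}
The same is true with $\bar\jj$ in place of $\jj_*$.

{\it Definition of the inverse.} Given $R$, let $\bar z=\bar S\av R$. Let $(V,\pi)$ solve \eqref{across} with
\[
f=R^\sharp-\big(\GG(\jj_*)-\GG(\bar\jj)\big)\,\jj\bar z ,
\]
and set
\[
SR=\bar z+(\delta^2\partial_\theta^{-1}\tilde V,\ \tilde\pi).
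\]
In the rest of the proof, $O(x)$ denotes a term whose weighted norm at $\sigma'$ is at most $xM^C(\sigma-\sigma')^{-C}|R|_\sigma$. The source $f$ is supported over $\Omega$ and carries the weight $W$, because $\GG(\jj_*)-\GG(\bar\jj)$ carries $w$ and $\jj\bar z$ carries $e^{\lambda t}$. So \eqref{acrossest} applies.

For $|\theta|\ge1$, the pair $(V,\pi)$ coincides with the solution of $\GG(\bar\jj)\{V^0,\pi^0\}=R^\sharp$. That solution has mean zero, since $R^\sharp$ has mean zero and $\bar\jj$ does not depend on $\theta$. By (G4), the mean of $\{V,\pi\}$ is $O(\delta)$, with the weight $W$. Consequently
\begin{equation}\label{jetS}
\av{\jj SR}=\jj\bar z,\qquad \jj SR=\jj\bar z+\{V,\pi\}+O(\delta).
\end{equation}
In particular $S$ has size $M^C$.

{\it The defect.} By \eqref{fast}, (G4) and \eqref{jetS}, up to an error $O(\delta^{1/2})$ the quantity $(\EE'(Z)SR)^\sharp$ is the oscillating part of
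\[
\GG(\jj_*)\big(\jj\bar z+\{V,\pi\}\big)=\GG(\bar\jj)\,\jj\bar z+R^\sharp .
\]
This oscillating part is $R^\sharp$. For the mean, the first identity in \eqref{jetS} gives
\[
\av{\EE'(Z)SR}-\EE'(\bar Z)\bar z
=\Big(-\bar D\cdot\big\langle(\Pi'(\jj)-\Pi'(\bar\jj))\,\jj SR\big\rangle,\ \big\langle(\Theta'(\jj)-\Theta'(\bar\jj))\,\jj SR\big\rangle\Big).
\]
Replacing $\jj$ by $\jj_*$ in the arguments of $\Pi'$ and $\Theta'$ costs $O(\delta^{1/2})$. After that, the averaged functions are supported in $|\theta|\le1$. By (G4) and \eqref{divest}, the right hand side is thus $O(\delta^{1/2})$. Finally, $\EE'(\bar Z)\bar z-\av R$ is the defect of $\bar S$.
\end{proof}

Note that $\bar\epsilon$ is not multiplied by $M^C$. This will allow us to apply the proposition with $M$ much larger than $1/\bar\epsilon$.

\section{Amplification of a layer by a layer}\label{sec5}

We now state the induction hypothesis and study the amplitude equation inside a strong layer. Let $m=3c_0+1$, and let $N$ be a large integer, to be fixed in Section \ref{sec6}. The parameter $a$ is assumed to exceed a threshold that depends only on $N$, $T$ and the moduli. We set
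\[
\ell=\log a,\qquad\delta=a^{-N},\qquad a_+=\exp(a^{1/3}),\qquad \ell_+=a^{1/3},\qquad\delta_+=a_+^{-N}.
\]

\begin{definition}
A {\bfi stage of strength $a$} consists of a state $\bar Z$ on $\T^3$, a phase with data $(\delta,k)$, an amplitude $b$ for $(\bar Z,k)$, and a state $Z$ on $\T^3\times\T_\delta$, with the following properties. All norms are taken at radius $1/a$.
\begin{itemize}
\item[\bf(S1)] $\|\bar\jj\|\le\ell^{10}$, $\|\det\bar F-1\|\le10^{-3}$ and $\|b\|\le a^{11/10}$.
\item[\bf(S2)] $\|\jj\|\le a^3$, $\|\jj-\jj_*\|\le\delta^{2/3}$ and $\|\EE(Z)\|\le\exp(-a^m)$.
\item[\bf(S3)] At $y=0$, let $\zeta$ solve $\zeta_t=-\bar L^T\zeta$, where $\zeta(T)$ is a unit vector orthogonal to $\xi(T)$ and $b(T)$. Then, at $y=0$ and for all $t\in[0,T]$,
\[
|b(T)|\,|\xi(T)|=a,\qquad |b(t)|\le a\ell^{10},\qquad \Big|\int_t^T\zeta\cdot b\,ds\Big|\ge a\ell^{-20}(T-t)^2 .
\]
\end{itemize}
\end{definition}

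At time $T$, the next wave vector will point in the unstable direction $\zeta(T)$. The last inequality ensures that at earlier times it is almost normal to the sheets, and in that position the sheets have little effect on the wave.

\begin{proposition}\label{amplify}
Given a stage of strength $a$, let $\Omega=\{|y|\le a^{-20},\ |\theta|\le1/2\}$. There are $k_+\in\delta_+\mathbb Z^3$ with $1/2\le|k_+|\le2$, a vector $b_0\perp k_+$ and a nondecreasing weight $w:[0,T]\to(0,1]$ with the following properties.
\begin{itemize}
\item[\bf(i)] On $\Omega$, the amplitudes for $(Z,k_+)$ satisfy \eqref{prop} with $W=w$ and $K=a^3$.
\item[\bf(ii)] $|b_0|\le a_+^{21/20}w(0)$ and $|b_0|\le\exp(-a^{2/5})$.
\item[\bf(iii)] At $(y,\theta)=(0,0)$, the amplitude $b_+$ for $(Z,k_+)$ with $b_+(0)=b_0$ satisfies {\rm(S3)}, with $a_+$, $\ell_+$, $L$ and $\xi_+=F^{-T}k_+$ in place of $a$, $\ell$, $\bar L$ and $\xi$.
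\end{itemize}
\end{proposition}

\begin{proof}
In this proof, $f\lesssim g$ and $f=O(g)$ mean $|f|\le\ell^Cg$, and $f\approx g$ means $f\lesssim g\lesssim f$. The symbols $\bar F,\bar L,\xi,b,B,\zeta$ denote values at $y=0$. The matrices $F$ and $L$ belong to $Z$ and are taken at an arbitrary point of $\Omega$.

\medskip
{\it Step 1: the wave vector.} By (S1) and (S3),
\[
|\bar F^{\pm1}|+|\bar L|\lesssim1,\qquad |\xi|\approx|\zeta|\approx|\xi\times\zeta|\approx1,\qquad |b|+|b_t|+|B|+|B_t|\lesssim a .
\]
The matrix $F_0=\bar F+B\otimes k$ and its inverse $\bar F^{-1}(I-B\otimes\xi)$ are $O(a)$. By (S2) we have $|\nabla_y\jj|\le a^4$, and $\Psi''=1$ on $\Omega$. So $F-F_0$ and its time derivative are at most $a^{-15}$ on $\Omega$, provided $N\ge30$. It follows that
\begin{equation}\label{Lmodel}
F^{-1}=F_0^{-1}+O(a^{-13}),\qquad L=\bar L+b\otimes\xi+O(a^{-12}).
\end{equation}

Choose the sign of $\zeta$ so that $\xi(T)\times\zeta(T)$ is a negative multiple of $b(T)$. Let $k^*=F_0(T)^T\zeta(T)$, so that $a^{-1}\lesssim|k^*|\lesssim a$. Let $k_+$ be a point of $\delta_+\mathbb Z^3$ closest to $k^*/|k^*|$. Put $\Sigma(t)=\int_t^T\zeta\cdot b\,ds$. Since $\zeta\cdot b$ vanishes at $T$ and has derivative $O(a)$, (S3) gives $|\Sigma|\approx a(T-t)^2$. The covector $\zeta+\Sigma\xi$ is transported by $\bar L+b\otimes\xi$, so it equals $F_0^{-T}k^*$. Thus
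\[
F^{-T}k=\xi+O(a^{-13}),\qquad |k^*|\,\xi_+=\zeta+\Sigma\xi+O(a^{-12}).
\]
Let $\nu$ be the direction of $F^{-T}k$ and let $\vartheta=|\nu\times\hat\xi_+|$. We obtain
\begin{equation}\label{angle}
\vartheta=\vartheta_0\,\big(1+O(a^{-10})\big),\qquad
\vartheta_0(t):=\frac{|\xi\times\zeta|}{|\xi|\,|\zeta+\Sigma\xi|}\approx\frac1{1+a(T-t)^2}.
\end{equation}

\medskip
{\it Step 2: the amplitude equation in a moving frame.} The vectors
\[
e_1=\frac{\nu\times\hat\xi_+}\vartheta,\qquad e_2=\hat\xi_+\times e_1=\frac{\nu-(\nu\cdot\hat\xi_+)\hat\xi_+}\vartheta
\]
form an orthonormal basis of $\xi_+^\perp$, with $e_1\cdot\nu=0$ and $e_2\cdot\nu=\vartheta$. Let $h$ be the projection of $|\xi|b$ onto $\nu^\perp$. By \eqref{Lmodel}, $L=h\otimes\nu+O(1)$. The vector $e_1$ is the direction of $F(k\times k_+)$, so
\[
\partial_te_1=Le_1-(e_1\cdot Le_1)e_1=O(1).
\]
Let $h'=h-(h\cdot e_1)e_1$. This vector is orthogonal to $\nu$ and $e_1$. Hence $|h\cdot\hat\xi_+|=\vartheta|h'|$ and $|h\cdot e_2|\le|h'|$.

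Now insert $h\otimes\nu$ for $L$ in \eqref{M}. In the basis $(e_1,e_2)$, the $(1,2)$ entry of $\MM$ is $-\beta\vartheta\,h\cdot e_1$, the $(2,1)$ entry is $-(1+\beta)\vartheta\,h\cdot e_1$, and the diagonal entries are $O(1+\vartheta|h'|)$. So the coordinates $x=(x_1,x_2)$ of an amplitude for $(Z,k_+)$ solve
\begin{equation}\label{frame}
x_t=\big(-\vartheta\,(h\cdot e_1)\,E+O(1+\vartheta|h'|)\big)x,\qquad E=\begin{pmatrix}0&\beta\\1+\beta&0\end{pmatrix}.
\end{equation}

Let $t_1=T-a^{-1/4}$. For $t\le t_1$, the matrix in \eqref{frame} is $O((T-t)^{-2})$ by \eqref{angle}. By the choice of $\zeta(T)$ we have $h=-ae_1+O(1+a(T-t))$. For $t\ge t_1$ we also have $a\vartheta_0\gtrsim a^{1/2}$, and therefore
\begin{equation}\label{window}
x_t=a\vartheta_0(t)\,\big(E+O(a^{-1/4})\big)x,\qquad t_1\le t\le T .
\end{equation}

\medskip
{\it Step 3: the gain.} By \eqref{range}, $E$ has the real eigenvalues $\pm\omega$, with $\omega=\sqrt{\beta(1+\beta)}>0$. Let $x^\pm$ be the coordinates in a basis of unit eigenvectors. The eigenvector $v=(v_1,v_2)$ for $\omega$ is proportional to $(\beta,\omega)$, so $v_2\ne0$. Define
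\[
w(t)=\exp\Big(-\int_t^T\varrho\,ds\Big),\qquad
\varrho(t)=\begin{cases}a^{1/100}(T-t)^{-2},&t<t_1,\\ (\omega+a^{-1/5})\,a\vartheta_0(t),&t\ge t_1.\end{cases}
\]
Gronwall's lemma, applied to $x$ before $t_1$ and to $(x^+,x^-)$ after $t_1$, proves (i). Moreover,
\[
\int_0^{t_1}\varrho\,dt\le a^{13/50},\qquad \Gamma:=\int_{t_1}^Ta\vartheta_0\,dt\approx a^{1/2}.
\]

From now on $(y,\theta)=(0,0)$. Let $b_+$ be the amplitude for which $x(t_1)$ is a positive multiple of $v$ and $|b_+(T)|\,|\xi_+(T)|=a_+$. Let $b_0=b_+(0)$. The bounds on $|k^*|$ give $a^{-2}a_+\le|b_+(T)|\le a^2a_+$. By \eqref{window}, the ratio $\chi=x^-/x^+$ solves $\chi_t=a\vartheta_0(-2\omega\chi+O(a^{-1/4}))$ as long as $|\chi|\le1$. Hence, on $[t_1,T]$,
\begin{equation}\label{cone}
|x^-|\le a^{-1/5}x^+,\qquad (\log x^+)_t=a\vartheta_0\,\big(\omega+O(a^{-1/4})\big).
\end{equation}
It follows that
\begin{equation}\label{back}
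\begin{aligned}
|b_+(t)|&\le C|b_+(T)|\exp\Big(-(\omega-a^{-1/5})\int_t^Ta\vartheta_0\,ds\Big),&&t\ge t_1,\\
|b_+(t)|&\le\exp(a^{13/50})\,|b_+(t_1)|,&&t\le t_1 .
\end{aligned}
\end{equation}
Consequently
\[
|b_0|/w(0)\le Ca^2a_+\exp\big(2a^{-1/5}\Gamma+2a^{13/50}\big)\le a_+^{21/20},
\]
because the exponent is $O(a^{3/10})$ and $\log a_+=a^{1/3}$. Since $w(0)\le e^{-\omega\Gamma}$, this proves (ii). From \eqref{back} we also get $|b_+(t)|\le Ca^2a_+\le a_+\ell_+^{10}$.

\medskip
{\it Step 4: the last inequality in {\rm(S3)}.} Let $s=a(T-t)$, let $\mathbf e_i=e_i(T)$, and let $\zeta_+$ be the covector that (S3) associates with $b_+$. Suppose first that $s\le\ell^2$. Then $\Sigma=O(1/a)$, and therefore
\[
e_i=\mathbf e_i+O(1/a),\qquad\vartheta_0=1+O(1/a),\qquad L=-a\,\mathbf e_1\otimes\mathbf e_2+O(1),
\]
and the scalar $\kappa$ of \eqref{M} for $\xi_+$ is $O(1)$. By \eqref{cone},
\[
b_+/|b_+(T)|=e^{-\omega s}(v_1\mathbf e_1+v_2\mathbf e_2)+O(a^{-1/5}).
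\]
The equation for $\zeta_+$ is $\partial_s\zeta_+=(-\mathbf e_2\otimes\mathbf e_1+O(1/a))\zeta_+$, and its leading matrix is nilpotent. With a suitable sign, this gives
\[
\zeta_+=v_2\mathbf e_1-(v_1+sv_2)\mathbf e_2+O(a^{-1/5}).
\]
Let $\varphi(s)=\zeta_+\cdot b_+/|b_+(T)|$, so that $\varphi(0)=0$. We use \eqref{tilt} and the relations $(1+\beta)v_1=\omega v_2$, $\beta v_2=\omega v_1$ to find
\begin{align*}
\varphi'(s)&=-(1+\beta)(v_2^2-v_1^2-sv_1v_2)e^{-\omega s}+O(a^{-1/5})\\
&=-v_2^2(1-\omega s)e^{-\omega s}+O(a^{-1/5}).
\end{align*}
Thus $\varphi=-v_2^2se^{-\omega s}+O(a^{-1/5}s)$. For some $c=c(\beta)>0$ and all $s\le\ell^2$, we get
\begin{equation}\label{phi}
\Big|\int_0^s\varphi\Big|\ge c\min(s^2,1).
\end{equation}

For $\ell^2\le s\le aT$, estimate \eqref{back} gives $|b_+|\le Ce^{-\omega\ell^2/2}|b_+(T)|$, while $|\zeta_+|\le|F(t)^{-1}|\,|F(T)|\lesssim a^2$. The integral of $|\varphi|$ over this range is at most $a^4e^{-\omega\ell^2/2}$, which tends to zero as $a\to\infty$. So \eqref{phi} holds for all $s\le aT$, with $c/2$ in place of $c$. Since $T\le1$ and $a=\ell_+^3$, we conclude that
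\[
\Big|\int_t^T\zeta_+\cdot b_+\Big|\ge\frac c{2a}\,|b_+(T)|\,(T-t)^2\ge a_+\ell_+^{-20}(T-t)^2 .\qedhere
\]
\end{proof}

\section{Construction of the singularity by stages}\label{sec6}

We now build an infinite sequence of stages and pass to the limit in the initial velocity. We fix $N>q$, large compared with $m$ and with the absolute exponents that appear below. None of these exponents depends on $N$ or on the stage. The {\it initial velocity} of a stage is the divergence free field on $\T^3$ obtained from $X_t(0)$ by evaluating the phase.

\subsection{The inductive step}

\begin{proposition}\label{step}
Given a stage of sufficiently large strength $a$, there is a stage of strength $a_+$. For every $s\in\mathbb N$, the two initial velocities differ in $C^s(\T^3)$ by at most
\begin{equation}\label{small}
C_s\exp\big(2N(s+1)a^{1/3}-a^{2/5}\big).
\end{equation}
\end{proposition}

\begin{proof}
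{\it Step 1: an approximate inverse at $Z$.} Let $\rho=a^{-3c_0-21}$ and $\lambda=\ell^{10c_0}$. By (S1), (S2) and \eqref{det}, the state $\bar Z$ is $(\ell^{10},\rho)$-regular and $Z$ is $(a^3,\rho)$-regular. Lemma \ref{torus} gives an approximate inverse at $\bar Z$ of size $a^C$ and defect $0$. We apply Proposition \ref{lift}(ii) with the trivial weight and $M=a^C$. It shows that $Z$ has an approximate inverse of size $a^C$ and defect $a^{C-N/2}$. The rate $\lambda$ is only a power of $\log a$, so $e^\lambda\le a_+$.

\medskip
{\it Step 2: insertion of the new layer.} Take $\Omega,k_+,b_0,w$ from Proposition \ref{amplify}. Let $\psi(y,\theta)=\psi_0(a^{20}y,\theta)$, where $\psi_0$ is a fixed cutoff of Gevrey class $2$, chosen so that $\psi$ is supported in $\Omega$ and $\psi(0,0)=1$. Then $\|\psi\|_{2\rho}\le C$. Let $b_+$ be the amplitude for $(Z,k_+)$ with $b_+(0)=\psi b_0$. By Lemma \ref{ode},
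\[
\|b_+(t)\|_{2\rho}\le a^C|b_0|\,w(t)/w(0)\le a_+^{11/10}w(t).
\]
Let $\jj_{+*}$ be the corresponding layered jet. By \eqref{coef}, its norm at radius $2\rho$ is at most $a^Ca_+^{11/5}$.

We apply Proposition \ref{lift} over $Z$, with the second phase $(\delta_+,k_+,\Omega,w)$ and with $M=a_+^2$. This $M$ exceeds every fixed power of $a$, in particular $\delta^{-2}$. Since $\exp(-a^m)\le\delta_+$, we obtain a state $Z^0$ with two phases such that
\[
\tn{\jj^0-\jj_{+*}}_{1,0}+|\EE(Z^0)|_1\le a_+^{C-N}.
\]
It has an approximate inverse of size $a_+^C$ and defect $a^{C-N/2}+a_+^{C-N/2}$. By the choice of $N$, Lemma \ref{newton} applies with $n=\lceil2a^m\rceil$. Together with \eqref{plain}, it gives a state $Z^1$ with
\begin{equation}\label{Z1}
\|\jj^1-\jj_{+*}\|_{\rho/4}\le a_+^{C-N},\qquad \|\EE(Z^1)\|_{\rho/4}\le a_+^{2N}\,2^{-n}\le\exp(-a^m).
\end{equation}

\medskip
{\it Step 3: evaluation of the old phase.} We evaluate the first phase in $Z$, $b_+$ and $Z^1$. This gives a state $\bar Z_+$ on $\T^3$, an amplitude for $(\bar Z_+,k_+)$, and a state $Z^2$ on $\T^3\times\T_{\delta_+}$. We keep the notation $b_+$ and $\jj_{+*}$. Let $\rho_+=\delta^2\rho/32$, so that $\rho_+/4\ge1/a_+$. By (G5), the bounds on $b_+$ and $\jj_{+*}$ and the estimates \eqref{Z1} persist at radius $2\rho_+$, and $\bar Z_+$ is $(a^3,\rho_+)$-regular. Since $a^3=\ell_+^9$, property (S1) holds for $(\bar Z_+,b_+)$. Property (S3) is Proposition \ref{amplify}(iii).

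It remains to improve the residual. We now use the norms with radius $\rho_+$, rate $\lambda_+=a^{3c_0}=a^{m-1}$ and the trivial weight. By Lemma \ref{torus} and Proposition \ref{lift}(ii) with $M=a_+^2$, the state $Z^2$ has an approximate inverse of size $a_+^C$ and defect $a_+^{C-N/2}$. With $n_+=\lceil2a_+^m\rceil$, we have
\[
(a_+^Cn_+)^{c_1}e^{\lambda_+}|\EE(Z^2)|_1\le\exp\big(Ca^{1/3}+a^{m-1}-a^m\big)\le\delta_+ .
\]
So Lemma \ref{newton} applies with $n_+$ steps. With \eqref{plain}, it gives a state $Z_+$ such that
\[
\|\jj_+-\jj_{+*}\|_{\rho_+/4}\le a_+^{C-N}\le\delta_+^{2/3},\qquad
\|\EE(Z_+)\|_{\rho_+/4}\le a_+^{2N}\,2^{-n_+}\le\exp(-a_+^m).
\]
Since $a^Ca_+^{11/5}+1\le a_+^3$, property (S2) holds as well.

Increments do not change the initial velocity. By \eqref{seed}, the initial velocities of the two stages thus differ by the curl of
\[
\delta_+^4\,\Psi(\delta_+^{-2}k_+\cdot y)\,\psi(y,\delta^{-2}k\cdot y)\ b_0\times k_+/|k_+|^2 .
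\]
The $C^s$ norm of this curl is at most $C_s\delta_+^{-2(s+1)}|b_0|$, which gives \eqref{small}.
\end{proof}

\subsection{The first stage}\label{first}

\begin{proposition}\label{base}
Let $\bar u$ be a divergence free trigonometric polynomial whose tensor $A$ does not vanish at the origin. There is $0<T\le\min(1,T_0)$ such that stages of strength $a$ exist for all large $a$, and their initial velocities tend to $\bar u$ in $W^{1,q}$ as $a\to\infty$.
\end{proposition}

\begin{proof}
Consider the scale of spaces of divergence free fields with norms $\sum_n(1+|n|)e^{\sigma|n|}|\hat u(n)|$, $0<\sigma\le1$. From index $\sigma$ to index $\sigma'<\sigma$, the map $u\mapsto\NN(u)-u\cdot\nabla u$ is bounded and Lipschitz on balls, with constant $C/(\sigma-\sigma')$. Under this hypothesis, the abstract Cauchy-Kovalevskaya theorem (\cite{Ni1977}) gives a solution with data $\bar u$ for a short time, in a space of smaller index. Its flow and pressure are holomorphic in a complex neighborhood of $\T^3$. They define a state $\bar Z$ with $\EE(\bar Z)=0$, which is $(K,\rho)$-regular for some fixed $K$ and $\rho$.

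The matrix $A^0=A(0,0)$ is symmetric, trace free and nonzero. So there is an orthonormal basis $(\xi^0,b^0,\zeta^0)$ with $\zeta^0\cdot A^0b^0\ne0$. Let $k$ be a point of $\delta\mathbb Z^3$ closest to $\xi^0$. Let $b$ be the amplitude whose initial value is a constant positive multiple of the projection of $b^0$ onto $k^\perp$, normalized by $|b(T,0)|\,|\xi(T,0)|=a$. Then $|b(0)|$ is comparable to $a$, and $\|b\|_{2\rho}\le Ca$ by Lemma \ref{ode}. Here and in the rest of this proof, multiplicative constants may depend on $\bar u$.

As $T$ and $\delta$ tend to zero, \eqref{tilt} shows that $(\zeta\cdot b)_t/|b(0)|$ at $y=0$ tends, up to sign and uniformly on $[0,T]$, to $(1+\beta)\,\zeta^0\cdot A^0b^0$. This number is not zero. We fix $T$ so small that $|(\zeta\cdot b)_t|\ge ca$ on $[0,T]$ for all large $a$, with $c>0$ fixed. Since $\zeta\cdot b$ vanishes at $T$, we get $|\int_t^T\zeta\cdot b|\ge ca(T-t)^2/2$. Thus (S1) and (S3) hold for large $a$.

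We apply Lemma \ref{torus} with the fixed rate $\lambda=K^{c_0}$, then Proposition \ref{lift} with the trivial weight and $M=a^2$, and then Lemma \ref{newton} with $n=\lceil2a^m\rceil$. The initial residual is at most $a^{C-N}$ and the defect is at most $a^{C-N/2}$. By the choice of $N$, the resulting state satisfies (S2).

Its initial velocity is $\bar u+\delta^2\Psi'(\delta^{-2}k\cdot y)\,b(0)$. The second term and its gradient are bounded by $Ca$ and are supported in a set of measure $2\delta$. So its $W^{1,q}$ norm is at most $Ca^{1-N/q}$, which tends to zero.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By density, we may assume that $\bar u$ is a nonconstant trigonometric polynomial. The Killing fields of $\T^3$ are constant, so after a translation its tensor $A$ does not vanish at the origin. Propositions \ref{base} and \ref{step} give stages of strengths $a_1$ and $a_{j+1}=\exp(a_j^{1/3})$, all on the same interval $[0,T]$. By \eqref{small}, their initial velocities converge in every $C^s$ to a smooth divergence free field $u_0$. If $a_1$ is large, then $\|u_0-\bar u\|_{W^{1,q}}<\varepsilon$.

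Let $(X_j,p_j)$ be the state on $\T^3$ obtained by evaluating the phase in the $j$-th stage, and let $J_j=\det\nabla X_j$. By (S2), (G5) and \eqref{det}, for each $s$ the $C^s$ norm of its jet is bounded by a fixed power of $a_j$. The $C^s$ norms of its residual, and of $J_j-1$ with two time derivatives, are bounded by a fixed power of $a_j$ times $\exp(-a_j^m)$.

Let $u_j=\partial_tX_j\circ X_j^{-1}$, with acceleration $\gamma_j$ and stress $\tau_j$. Then
\begin{align*}
(\gamma_j-\dv\tau_j)\circ X_j&=(\partial_t^2X_j-\dv\Pi_j)+(1-J_j^{-1})\dv\Pi_j,\\
\big((\partial_t+u_j\cdot\nabla)\dv u_j\big)\circ X_j&=\partial_t^2\log J_j .
\end{align*}
Composition with $X_j^{-1}$ costs a fixed power of $a_j$ in $C^3$. By \eqref{spatial}, it follows that $\partial_tu_j+u_j\cdot\nabla u_j-\NN(u_j)\to0$ in $C([0,T];H^3)$.

Suppose that the solution with data $u_0$ had lifespan $T_*>T$. By Proposition \ref{local}(ii), the gradients $\nabla u_j(T)$ would be uniformly bounded. But \eqref{Lmodel} and (S3) give
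\[
|\nabla u_j(T,X_j(T,0))|\ge a_j/2\longrightarrow\infty .
\]
Hence $T_*\le T\le T_0$, and Proposition \ref{local}(i) completes the proof.
\end{proof}

\section{Examples}\label{sec7}

\paragraph{The nonholonomic system near rest.}
In the formulation of \cite{GBYo2015}, the reduced Lagrangian is the quadratic energy $\int(\frac12|u|^2+\frac14\alpha_1|A|^2)$. On the constraint $A=L+L^T$ it is equivalent to $\|u\|_{H^1}^2$. Take $\bar u=0$ and $q=2$ in Theorem \ref{main}. Under \eqref{range}, we find smooth motions with arbitrarily small initial energy and arbitrarily short lifespan, whatever the viscosity. Thus the reduced nonholonomic dynamics \eqref{RE} on $\T^3$ is incomplete in every energy neighborhood of the rest state.

\paragraph{Moduli close to the second grade fluid.}
Let $\alpha_2=-\alpha_1+\epsilon$. Condition \eqref{range} holds for every $\epsilon>0$. So the three-dimensional second grade and averaged Euler equations are limits of equations with smooth blow-up. A proof of global regularity for them would have to break down when an arbitrarily small positive multiple of $A^2$ is added to the stress.

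\begin{remark}[\textbf{What is not proved}]\label{limits}{\rm
The argument bounds the lifespan, but it does not locate the singularity or give its rate. It makes no statement for $-2\alpha_1\le\alpha_2\le-\alpha_1$, where the matrix $E$ has no positive eigenvalue. For the second grade fluid, $\beta=0$, there is a structural obstruction to the method. By \eqref{M}, the vector $e^{\mu t/\alpha_1}|\xi|^2b$ is then the projection onto $\xi^\perp$ of a transported covector, which for $\mu=0$ reflects Kelvin's theorem. The gain of a short wave is therefore bounded by a power of the deformation, and this is too little for the smooth data constructed here.}
\end{remark}

\end{document}
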